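# Infinitely many solutions of the Bahri–Coron problem in every domain with nontrivial homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet problem for $-\Delta u=|u|^{4/(N-2)}u$ has infinitely many solutions in every smooth bounded domain of $\mathbb R^N$, $N\ge3$, with nonzero reduced homology. No symmetry, smallness or nondegeneracy assumption is made.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be a smooth bounded connected open set, and let $p=\frac{N+2}{N-2}$. The solutions of

$$-\Delta u=|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega \tag{1}$$

are the critical points in $H^1_0(\Omega)$ of $J(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}$. Let $c_\infty$ be the energy of a positive solution on $\mathbb R^N$.

**Previous results.** Bahri and Coron [BC] proved that (1) has a positive solution if $H_\ell(\Omega;\mathbb Z/2)\neq0$ for some $\ell\ge1$. Multiplicity has been obtained for special domains.

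- If $\Omega$ has a sufficiently small hole, there is a second solution (Clapp–Weth [CW]). The number of solutions tends to infinity as the hole shrinks (Ge–Musso–Pistoia [GMP]; see also [DM]).
- Suitable domains with large finite symmetry groups have a prescribed finite number of solutions (Clapp–Pacella [CP], Clapp–Faya [CF]).
- There are infinitely many solutions in an annulus (Kazdan–Warner [KW]), and more generally when $\overline\Omega$ is invariant under a compact group of linear isometries all of whose orbits in $\overline\Omega$ are infinite. Guo, Li, Pistoia and Yan [GLPY] found infinitely many nonradial solutions in annuli whose positive radial solution is nondegenerate.

Clapp and Faya conjectured that multiplicity holds in all the domains considered by Bahri and Coron. The question of infinitely many sign-changing solutions in such domains is raised in [GLPY]. To my knowledge, even a second pair $\pm u$ of solutions was not known in general.

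**Theorem 1.** *Suppose that $H_\ell(\Omega;\mathbb Z)\neq0$ for some $\ell\ge1$. Then (1) has infinitely many solutions. More precisely, it has a positive solution, and it has either infinitely many positive solutions or a sequence of sign-changing solutions with energy tending to infinity.*

This covers all Bahri–Coron domains, and also domains whose reduced homology is nonzero odd torsion. It does not cover acyclic noncontractible domains, which exist only for $N\ge4$. It does not assert that there are sign-changing solutions when there are infinitely many positive ones.

Let $\mathbb F$ be a finite prime field. Call a solution $u_0$ *essential over $\mathbb F$* if it is isolated and its critical groups $H_*(\{J\le J(u_0)\},\{J\le J(u_0)\}\setminus\{u_0\};\mathbb F)$ are not all zero. Nondegenerate solutions are essential.

**Theorem 2.** *Suppose that $H_\ell(\Omega;\mathbb F)\ne0$ for some $\ell\ge1$, and that $u_0$ is a positive solution, essential over $\mathbb F$. For every sufficiently large power $k$ of $\operatorname{char}\mathbb F$ there is a sign-changing solution $v_k$ with*

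$$J(v_k)=J(u_0)+n_kc_\infty+a_k,\qquad n_k\in\{1,\dots,k\},\qquad 0<a_k\le Ck^{1-N}.$$

*Moreover $n_k\to\infty$.*

**Theorem 3.** *Suppose that $H_\ell(\Omega;\mathbb F)\neq0$, where $\ell\ge1$ and either $\ell$ is odd or $\mathbb F=\mathbb Z/2$. If the set of positive solutions is finite, it contains a solution that is essential over $\mathbb F$. In particular it is not empty.*

These two theorems imply Theorem 1. Indeed, if the reduced homology mod 2 vanishes, the reduced integral homology is finite of odd order. A prime dividing that order gives nonzero homology in two consecutive positive degrees, one of which is odd.

**Method.** We subtract $k$ bubbles from $u_0$. With the bubbles on a regular polygon, this ansatz is due to [DMPP] and [GLPY]; using their number as the large parameter goes back to [WY]. Here all centres and scales are free. Section 3 gives a reduction that is uniform in $k$. Section 4 constructs descent directions, in the spirit of Bahri [B], which confine a min-max to the region where the reduction is valid. Section 5 finds a homologically nontrivial family of configurations lying on boundary curves of bounded length. Its min-max level exceeds $J(u_0)+kc_\infty$ by a positive amount $O(k^{1-N})$. Bubbles may be lost in the limit, but each carries away exactly $c_\infty$, so this excess survives. Theorem 3 refines the argument of [BC].

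## 2. Notation and the Green function

Put $\nu=\frac{N-2}2$, $r=\frac{p+1}p$ and $f(t)=|t|^{p-1}t$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Dirichlet product and norm, and $|\cdot|_s$ for the $L^s$ norm. The bubbles are

$$U_{x,\mu}(y)=\alpha\Big(\frac{\mu}{\mu^2+|y-x|^2}\Big)^{\nu},\qquad -\Delta U_{x,\mu}=U_{x,\mu}^p.$$

Put $b=\int_{\mathbb R^N}U_{0,1}^p$. Let $W_{x,\mu}$ be the orthogonal projection of $U_{x,\mu}$ onto $H_0^1(\Omega)$. Functions in $H^1_0(\Omega)$ are extended by zero.

We use Struwe's theorem [St]. Along a subsequence, a Palais–Smale sequence is the sum of its weak limit, which solves (1), finitely many concentrating profiles, and a term tending to zero. The energies add. The profiles are nonzero solutions on $\mathbb R^N$ or on a half-space, and those of one sign are $\pm$ bubbles.

Fix a smooth function $d$ on $\overline\Omega$, positive in $\Omega$, with $|\nabla d|\le1$ and $d=\operatorname{dist}(\cdot,\partial\Omega)$ near $\partial\Omega$. Write the Green function as

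$$G(x,y)=|x-y|^{2-N}-H(x,y)=|x-y|^{2-N}\Theta(x,y),$$

with $\Theta(x,x)=1$. Set $H(x,y)=|x-y|^{2-N}$ for $y\notin\Omega$. With $\varrho=|x-y|+d(x)+d(y)$, the estimates of [Z] and the maximum principle give

$$G\asymp\frac{d(x)d(y)}{|x-y|^{N-2}\varrho^2},\qquad 0<H\le C\varrho^{2-N},\qquad \Theta\ge\tfrac12\ \text{ if }|x-y|\le\tfrac12\operatorname{dist}(x,\partial\Omega). \tag{2}$$

**Lemma 4.** *Let $\Theta_0=1-\big(1+4d(x)d(y)/|x-y|^2\big)^{-\nu}$. Then $H(x,x)\asymp d(x)^{2-N}$, and for $x\ne y$*

$$|\nabla_x\log(\Theta/\Theta_0)|\le Cd(x)^{-1/2},\qquad \big|\nabla\log\big(d(x)^{N-2}H(x,x)\big)\big|\le C.$$

*Proof.* Fix $y$ and let $P=|x-y|^2+4d(x)d(y)\asymp\varrho^2$. Taylor's formula and $|\nabla d|^2=1+O(d)$ give

$$|\nabla P|^2=4P+O(d(y)\varrho^2),\qquad \Delta P=2N+O(d(y)).$$

Hence $g=H(\cdot,y)-P^{-\nu}$ vanishes on $\partial\Omega$ and satisfies $|\Delta g|\le Cd(y)\varrho^{-N}$. Since $G(x,\zeta)\le Cd(\zeta)|x-\zeta|^{1-N}$,

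$$|g(x)|\le Cd(y)\int|x-\zeta|^{1-N}\big(|\zeta-y|+d(y)\big)^{1-N}d\zeta\le Cd(y)\varrho^{2-N}.$$

Scaled elliptic estimates on $\Omega\cap B(x,c\varrho)$ give $|\nabla g|\le Cd(y)\varrho^{1-N}$ and $[\nabla g]_{C^{1/2}}\le Cd(y)\varrho^{1/2-N}$. Taking $x=y$ and using symmetry proves the assertions on $H(x,x)$. Expanding at the nearest boundary point when $d(x)\ll\varrho$, we also get

$$|g/d|\le Cd(y)\varrho^{1-N},\qquad |\nabla(g/d)|\le Cd(y)\varrho^{1/2-N}d(x)^{-1/2}.$$

Now put

$$G_0=|x-y|^{2-N}\Theta_0=4\nu\,d(x)d(y)\int_0^1\big(|x-y|^2+4s\,d(x)d(y)\big)^{-N/2}ds.$$

Then $d/G_0\le C\varrho^N/d(y)$ and $|\nabla(d/G_0)|\le C\varrho^{N-1}/d(y)$. To see this, use the first expression when $|x-y|\ll\varrho$ and the second otherwise. Thus $\Theta/\Theta_0=1-g/G_0$ has gradient $O(d(x)^{-1/2})$. It is bounded below by (2). ∎

## 3. Reduction with many bubbles

In Sections 3–6 we assume the hypotheses of Theorem 2.

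**The background.** Let $E=\ker J''(u_0)$, and let $B$ be the closed ball of small radius $\rho$ in $E$. For $\xi\in B$ let $u_\xi\in u_0+\xi+E^\perp$ be the solution near $u_0$ of $\nabla J(u_\xi)\in E$. Put $\varphi(\xi)=J(u_\xi)-J(u_0)$, so that $\nabla J(u_\xi)=\nabla\varphi(\xi)$.

The map $u\mapsto(-\Delta)^{-1}\big(d^p(u/d)^p\big)$ is analytic near $u_0$ in the space of $C^1$ functions vanishing on $\partial\Omega$. Hence $\varphi$ is analytic. Łojasiewicz's inequality and the local conic structure of semianalytic sets [Ło], together with the shifting theorem [Ch], give the following for small $\rho$.

- **(B1)** The only critical point of $\varphi$ is $0$, and $|\varphi|\le C|\nabla\varphi|^{1+\gamma_0}$ for some $\gamma_0>0$.
- **(B2)** $\partial B$ is transverse to $\{\varphi=0\}$.
- **(B3)** Inclusion induces an isomorphism $H_*(\{\varphi\le0\},\{\varphi<0\})\cong H_*(B,\{\varphi<0\})$. Up to a shift of degree these are the critical groups of $u_0$.

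If $E=0$, then $B$ is a point. Put $\tilde u_\xi=(-\Delta)^{-1}u_\xi^p$. Both $u_\xi$ and $\tilde u_\xi$ are comparable to $d$. They and their $\xi$-derivatives are bounded in $C^2(\overline\Omega)$, and $-\Delta u_\xi\asymp u_\xi^p$.

**The parameters.** Let $k$ be large and $1\le n\le k$. Set

$$\eta=k^{1-N},\qquad L=\log k,\qquad \mathcal P_n=B\times\big(\Omega\times(0,\infty)\big)^n.$$

For $z=(\xi,(x_i,\mu_i)_i)\in\mathcal P_n$ write $U_i=U_{x_i,\mu_i}$, $W_i=W_{x_i,\mu_i}$ and $\theta_i=U_i-W_i$. Also put

$$d_i=d(x_i),\qquad q_i=\mu_i^\nu,\qquad D_{ij}=\mu_i^2+\mu_j^2+|x_i-x_j|^2,\qquad \epsilon_{ij}=q_iq_jD_{ij}^{-\nu}.$$

The approximate solution is $u=W_0-\sum_{i\ge1}W_i$, where $W_0=u_\xi$. Define

$$\mathcal A_i=b\,q_i\tilde u_\xi(x_i),\qquad \mathcal H_i=\tfrac{\alpha b}2q_i^2H(x_i,x_i),\qquad \mathcal E_{ij}=\alpha b\,\epsilon_{ij}\Theta(x_i,x_j).$$

Let $\mathcal A=\sum\mathcal A_i$, $\mathcal H=\sum\mathcal H_i$, $\mathcal E=\sum_{i<j}\mathcal E_{ij}$ and $T=\mathcal A+\mathcal H+\mathcal E$. We work in

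$$\mathcal M_n=\{z\in\mathcal P_n:T<\eta L^4\},$$

and allow errors of size $\mathsf e=k^{-1-1/N}T$. Constants do not depend on $k,n,z$, and $o(1)$ refers to $k\to\infty$.

Put $\delta=T^{1/(N-2)}\le k^{-1-1/(N-2)}L^4$. We have $\mathcal A_i\asymp q_id_i$ and $\mathcal H_i\asymp(\mu_i/d_i)^{N-2}$, so $\mu_i/d_i\le C\delta$. Using (2) and distinguishing whether $\Theta\ge\frac12$, we get

$$q_iq_jH(x_i,x_j)\le C\sqrt{\mathcal H_i\mathcal H_j},\qquad \epsilon_{ij}\le C\big(\mathcal E_{ij}+\sqrt{\mathcal H_i\mathcal H_j}\big). \tag{3}$$

Each of these is $O(T)$. Their sums over $j\neq i$ are $O(\sqrt k\,T)$, and their sums over all pairs are $O(kT)$.

Let $\tilde T=T\log(k/T)$ and $\beta=\min(2,\frac{p+1}2)$. Let $\kappa=1$ if $N=3$, and $\kappa=2-\frac1{N-1}$ if $N\ge4$. Then

$$\delta T+k\delta^2T+\tilde T^\beta+\sum_{i\ne j}(\mu_i/d_i)^\kappa\epsilon_{ij}\le C\mathsf e. \tag{4}$$

For the third term use $\beta-1\ge\frac1{N-2}$. The last sum is $O(\sqrt k\,T^2)$ if $N=3$, and $O(k\delta^\kappa T)$ if $N\ge4$.

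**Derivatives.** A vector field $Y$ on $\mathcal P_n$ is *admissible* if

$$|Y\xi|\le1,\qquad |Y\mu_i|\le\mu_i,\qquad Yx_i=X(x_i),$$

where $X$ is a single smooth field on $\overline\Omega$, vanishing on $\partial\Omega$, with $|DX|\le1$. Extend $X$ by zero. On functions of $(z,y)$ put $\mathcal D=Y+X\cdot\nabla_y$. We write

$$g=O_*(h)\quad\text{if }\ |g|+|\mathcal Dg|\le Ch\ \text{ for every admissible }Y.$$

Such bounds can be integrated in $y$, because $Y\int g=\int(\mathcal Dg+g\operatorname{div}X)$.

Let $\mathcal D$ act on $G$ and $H$ in both variables. Since $|X|\le\operatorname{dist}(\cdot,\partial\Omega)$, the gradient estimate for positive harmonic functions gives $|\mathcal DH|\le CH$. It also gives $|\mathcal DG|\le CG$, unless $|x-y|$ is less than half the distance of $x$ or $y$ from $\partial\Omega$. In that case $G\ge\frac12|x-y|^{2-N}$, and the same bound holds because $X$ is Lipschitz. In $\Omega$ we have Green's formulas

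$$W_i=\frac\alpha b\int_\Omega G(\cdot,y)U_i^p\,dy,\qquad \theta_i=\frac\alpha b\int_{\mathbb R^N}H(\cdot,y)U_i^p\,dy. \tag{5}$$

It follows that each of $U_i,W_i,\theta_i,W_0,\mathcal A_i,\mathcal H_i,\epsilon_{ij},\mathcal E_{ij}$ is $O_*$ of itself.

Let $\mathcal Z$ be the span of $E$ and of the derivatives of the $W_i$ with respect to $x_i$ and $\mu_i$.

**Proposition 5.** *Fix $\rho$ small. For large $k$ and $z\in\mathcal M_n$ there is a unique $\phi\in\mathcal Z^\perp$, in a ball of fixed small radius, with $\nabla J(u+\phi)\in\mathcal Z$. It satisfies $\|\phi\|^2\le C\mathsf e$. The function $F(z)=J(u+\phi)-J(u_0)-nc_\infty$ is $C^1$, is invariant under permutations of the bubbles, and satisfies*

$$F=\varphi+\mathcal A+\mathcal H-\mathcal E+O_*(\mathsf e). \tag{6}$$

*Moreover $\|\nabla J(u+\phi)\|\le C|F'|$, where $F'=\big(\nabla_\xi F,(\mu_i\nabla_{x_i}F,\mu_i\partial_{\mu_i}F)_i\big)$.*

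*Proof.* **Step 1: pair interactions.** We have $\theta_j=\alpha q_jH(x_j,\cdot)(1+O_*(\delta^2))$. This is immediate outside $\Omega$. Inside, it follows from the maximum principle and the gradient estimate for harmonic functions. By (5), for all $i,j\ge1$,

$$\int_{\mathbb R^N}U_i^p\theta_j=\alpha b\,q_iq_jH(x_i,x_j)\big(1+O_*(\delta^2)\big). \tag{7}$$

By conformal invariance, $\int_{\mathbb R^N}U_i^pU_j$ depends only on $\epsilon_{ij}$. For concentric bubbles with small scale ratio $t$ it equals $\alpha t^\nu\big(b+O(t^2|\log t|)\big)$, and the error keeps this bound under $t\partial_t$. Hence it equals $\alpha b\,\epsilon_{ij}(1+O_*(\delta^2))$ for $i\neq j$. Next,

$$\epsilon_{ij}\Theta(x_i,x_j)-\big(\epsilon_{ij}-q_iq_jH(x_i,x_j)\big)=O_*\Big(q_iq_jH(x_i,x_j)\frac{\mu_i^2+\mu_j^2}{D_{ij}}\Big).$$

Say $\mu_i\ge\mu_j$. The last bound is $O(\delta^2\sqrt{\mathcal H_i\mathcal H_j})$ if $|x_i-x_j|\ge d_i/2$, and $O(\delta\mathcal E_{ij})$ otherwise.

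The functions $\tilde u_\xi$ and $\mathcal D\tilde u_\xi$ are Lipschitz on $\mathbb R^N$, and $\int U_i^p|y-x_i|=Cq_i\mu_i\le C\delta\mathcal A_i$. Using (4), we conclude that

$$\sum_{1\le i<j}\langle W_i,W_j\rangle=\mathcal E+O_*(\mathsf e),\qquad \sum_{i\ge1}\int W_0^pW_i=\sum_{i\ge1}\int U_i^p\tilde u_\xi=\mathcal A+O_*(\mathsf e). \tag{8}$$

In particular $\sum_{0\le i<j}\langle W_i,W_j\rangle\le CT$.

**Step 2: overlaps.** Put $\sigma=\sum_{i\ge0}W_i$, $m=\max_{i\ge0}W_i$ and $w=\sigma-m$. We claim that

$$\int\sigma^{p+1-s}w^s\le C\,\tilde T^{\min(s,(p+1)/2)}\qquad(1\le s\le p+1). \tag{9}$$

Fix $i\ne j$ and let $a=\langle W_i,W_j\rangle$. For $t>0$ the function $v=\min(tW_i,W_j/t)$ is superharmonic, as is $W_i$. Therefore

$$\|v\|^2\le\langle v,tW_i\rangle\le a.$$

Where $t^2\le W_j/W_i\le4t^2$ we have $W_iW_j\le4v^2$. Sum over dyadic $t\in[a,1/a]$. On the remaining set, $W_iW_j\le Ca^2(W_i^2+W_j^2)$. Sobolev's inequality gives $|W_iW_j|_{(p+1)/2}\le Ca\log(1/a)$.

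Since $\sigma w\le\sum_{i\ne j}W_iW_j$, concavity gives $|\sigma w|_{(p+1)/2}\le C\tilde T$. This proves (9) for $s\ge\frac{p+1}2$. For $s=1$ use $\sigma^pw\le C\big(\sum_{i\ne j}W_i^pW_j+w^{p+1}\big)$. Hölder's inequality gives the other cases.

**Step 3: energy and residual of $u$.** Since $\theta_i\le\min(U_i,Cq_id_i^{2-N})$,

$$\theta_i\le C\Big(\frac{\mu_i+|y-x_i|}{d_i}\Big)^sU_i\qquad(0\le s\le N-2).$$

Put $R_i=U_i^{p-1}\theta_i$. As $\kappa<2$, the Newtonian potential of $(1+|y|)^\kappa U_{0,1}^p$ is $O(U_{0,1})$. Taking $s=\kappa$ for the first estimate below, and $s=0,1$ for the others, we obtain

$$\int R_iU_j\le C(\mu_i/d_i)^\kappa\epsilon_{ij},\qquad \int R_i\theta_i\le C\delta\mathcal H_i,\qquad \int R_iW_0\le C\delta\mathcal A_i. \tag{10}$$

With $s=\min(N-2,\frac{N+1}2)$ we get $|R_i|_r\le C(\mu_i/d_i)^s$. Thus $(\sum|R_i|_r)^2$ is $O(T^2)$ for $N\le5$ and $O(k\delta^3T)$ for $N\ge6$. Together with (9), this shows that

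$$\mathcal B:=\sigma^{p-1}w+\sum R_i\quad\text{satisfies}\quad|\mathcal B|_r^2\le C\mathsf e.$$

Write $u=\sum s_iW_i$ with $s_i=\pm1$. Then

$$\frac{|u|^{p+1}}{p+1}=\sum_i\frac{W_i^{p+1}}{p+1}+\sum_{i\ne j}s_is_jW_i^pW_j+O_*(\sigma^{p+1-\beta}w^\beta),$$

$$f(u)=\sum_is_iW_i^p+O_*(\sigma^{p-1}w).$$

Where $w\le m/2$ these follow by expanding about the largest $W_i$. Elsewhere $\sigma\le3w$, and each term obeys the bound separately. Also $U_i^p-W_i^p=O_*(R_i)$. Hence

$$\mathcal R:=W_0^p-\sum U_i^p-f(u)=O_*(\mathcal B),\qquad \nabla J(u)=\nabla\varphi+(-\Delta)^{-1}\mathcal R,$$

and

$$J(u)=\sum_iJ(W_i)+\sum_{i<j}s_is_j\Big(\langle W_i,W_j\rangle-\int W_i^pW_j-\int W_j^pW_i\Big)+O_*(\mathsf e).$$

For $i\ge1$ we have

$$J(W_i)=c_\infty+\tfrac12\int U_i^p\theta_i+O_*\Big(\int R_i\theta_i\Big),\qquad \int W_i^pW_j=\langle W_i,W_j\rangle+O_*\Big(\int R_iW_j\Big).$$

So (4), (7), (8) and (10) give

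$$J(u)=J(u_0)+nc_\infty+\varphi+\mathcal A+\mathcal H-\mathcal E+O_*(\mathsf e). \tag{11}$$

**Step 4: the linearized operator.** Put $V=p|u|^{p-1}$, $V_0=pu_0^{p-1}$ and $V_i=pU_i^{p-1}$. Consider $(-\Delta)^{-1}V_i$, on $H_0^1(\Omega)$ for $i=0$ and on $D^{1,2}(\mathbb R^N)$ for $i\ge1$. Let $e_{il}$ be orthonormal eigenfunctions for its eigenvalues $\lambda_{il}\ge1$. For $i\ge1$ these are multiples of $U_i$, with eigenvalue $p$, and of its parameter derivatives, with eigenvalue $1$ [BE]. All other eigenvalues are at most some $\lambda_*<1$.

Let $\hat e_{il}$ be the projections onto $H^1_0(\Omega)$, and let $\mathcal Y$ be their span. Those with $\lambda_{il}=1$ span $\mathcal Z$. We have $|\hat e_{il}|\le CW_i$, and $|e_{il}-\hat e_{il}|\le C\theta_i$ for $i\ge1$. By Step 1 their Gram matrix is $\mathrm{Id}+O(T)$ in operator norm. As in Step 3,

$$\sum_{i,l}|V\hat e_{il}-V_ie_{il}|\le C\mathcal B+C\rho u_0^p.$$

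So on $\mathcal Y$ the operator $(-\Delta)^{-1}V$ differs from $\operatorname{diag}(\lambda_{il})$ by $O(\rho)+o(1)$.

Now let $\psi\perp\mathcal Y$ with $\|\psi\|=1$. For a small fixed $\gamma>0$, consider the disjoint sets $\Omega_i=\{\sigma-W_i\le\gamma W_i\}$. Outside their union $\sigma\le C_\gamma w$, so $V$ is $o(1)$ in $L^{N/2}$ there. Put

$$g_i=pW_i^{p-1}\psi\mathbf 1_{\Omega_i},\qquad Q=\sum\int g_i\psi.$$

Then $\int V\psi^2\le(1+C\gamma)Q+o(1)$ and $Q\le\|\sum g_i\|_{H^{-1}}$. The inequalities

$$2|\psi(x)\psi(y)|\le\psi(x)^2\frac{W_j(y)}{W_i(x)}+\psi(y)^2\frac{W_i(x)}{W_j(y)},\qquad(-\Delta)^{-1}W_j^p\le CW_j$$

give

$$\sum_{i\ne j}|\langle g_i,g_j\rangle_{H^{-1}}|\le C\sum_i\int_{\Omega_i}W_i^{p-2}(\sigma-W_i)\psi^2\le C\gamma Q.$$

By the spectral theorem,

$$\|g_i\|_{H^{-1}}^2\le\lambda_*\int g_i^2/V_i+\sum_l\Big(\int g_ie_{il}\Big)^2.$$

Since $\int V_i\psi e_{il}=0$, we have $\sum_{i,l}|\int g_ie_{il}|\le\int(C_\gamma\mathcal B+C\rho u_0^p)|\psi|$. Therefore

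$$Q^2\le(\lambda_*+C\gamma+C\rho)Q+C\rho^2+o(1).$$

For small $\gamma$ and $\rho$, this bounds $\int V\psi^2$ by a constant less than $1$. Consequently $J''(u)$ is uniformly bounded, and its compression to $\mathcal Z^\perp$ has a uniformly bounded inverse.

**Step 5: the correction.** For every $\gamma>0$,

$$|f'(u+\phi)-f'(u)|\le\gamma|u|^{p-1}+C_\gamma|\phi|^{p-1}.$$

So $J''(u+\phi)\to J''(u)$ as $\|\phi\|\to0$, uniformly in $k$ and $z$. The contraction principle and the implicit function theorem give $\phi$, of class $C^1$ in $z$, with

$$\nabla J(u+\phi)=\nabla\varphi+\sum_{\lambda_{il}=1}c_{il}\hat e_{il},\qquad \|\phi\|^2+\sum c_{il}^2\le C\mathsf e.$$

By elliptic regularity $\phi\in H^2$. Put $\mathcal N(u,\phi)=\frac{|u+\phi|^{p+1}-|u|^{p+1}}{p+1}-f(u)\phi$. Then

$$J(u+\phi)-J(u)=\tfrac12\|\phi\|^2+\int\Big(\mathcal R-\sum c_{il}V_ie_{il}\Big)\phi-\int\mathcal N(u,\phi).$$

The right side is stationary with respect to $\phi\in H_0^1$ and to the $c_{il}$. To differentiate it along $Y$, we may therefore freeze the $c_{il}$ and transport $\phi$ by the flow of $X$, so that $\mathcal D\phi=0$. The expression and its derivative are then bounded by a constant times

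$$\|\phi\|^2+\int\Big(\mathcal B+\sum|c_{il}|(-\Delta W_i)\Big)|\phi|+\int\big(|\mathcal N|+\sigma|\partial_u\mathcal N|\big).$$

The Gram matrix of the $W_i$ is bounded, so the middle term is $O(\mathsf e)$. Since $\sigma\le|u|+2w$, the last integrand is at most

$$C\big(|u|^{p-1}\phi^2+|\phi|^{p+1}+\mathcal B|\phi|+w^{p+1}\big).$$

Its integral is also $O(\mathsf e)$. With (11) this proves (6).

Finally, write $\nabla J(u+\phi)=\sum c'_{il}\hat e_{il}$, and let $\partial$ be one of the derivatives defining $F'$. Differentiating $\phi\perp\mathcal Z$ gives

$$\partial F=\sum c'_{il}\big(\langle\hat e_{il},\partial u\rangle-\langle\partial\hat e_{il},\phi\rangle\big).$$

The matrix of this system is within $O(\rho)+o(1)$ of a diagonal matrix with bounded inverse. Hence $|c'|\le C|F'|$. ∎

## 4. Two descent directions

The first lemma allows for bubbles lying inside the cores of larger ones.

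**Lemma 6.** *For each $z\in\mathcal M_n$ there are numbers $1\le\lambda_i\le2k+1$ such that $Y=\sum\lambda_i\mu_i\partial_{\mu_i}$ satisfies, at $z$,*

$$YF\le\nu(\mathcal A+2\mathcal H-2\mathcal E)+CL^{-6}T.$$

*Proof.* We have $\mu_i\partial_{\mu_i}\mathcal E_{ij}=\nu\vartheta_{ij}\mathcal E_{ij}$, where $\vartheta_{ij}=1-2\mu_i^2/D_{ij}\ge-1$.

Write $j\prec i$ if $j\ne i$ and $D_{ij}\le L^6\mu_i^2$. In that case

$$\mu_j/\mu_i\le L^6\epsilon_{ij}^{1/\nu}\le k^{-2},\qquad |x_i-x_j|=o(d_i).$$

So $d_j\asymp d_i$, $\mathcal E_{ij}\asymp\epsilon_{ij}$ and $\mathcal A_j+\mathcal H_j\le CL^{6\nu}\mathcal E_{ij}T$. Let $S$ be the set of $j$ with $j\prec i$ for some $i$. Then $\sum_{j\in S}(\mathcal A_j+\mathcal H_j)\le CL^{6\nu}T^2$.

Set $\lambda_j=1$ for $j\notin S$, and $\lambda_j=1+2\,\#\{l\in S:\mu_l\ge\mu_j\}$ for $j\in S$. If $j\prec i$, then $\lambda_j\ge\lambda_i+2$ and $\vartheta_{ji}\ge1-2k^{-4}$. If neither $j\prec i$ nor $i\prec j$, then $\vartheta_{ij},\vartheta_{ji}\ge1-2L^{-6}$. In all cases

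$$\lambda_i\vartheta_{ij}+\lambda_j\vartheta_{ji}\ge2-4L^{-6}.$$

Now apply (6), noting that $k\mathsf e+kL^{6\nu}T^2=o(L^{-6}T)$. ∎

The second lemma pushes bubbles away from the boundary.

**Lemma 7.** *Fix a small $\tau_0>0$ and let $k$ be large. For each $z\in\mathcal M_n$ there is a smooth field $Y$ with $Y\xi=0$, $0\le Y\mu_i\le k\mu_i$ and $Yd_i\ge0$ everywhere, such that at $z$*

$$\max(YF,Y\mathcal H)\le-c\,\mathcal H+C\sum_i\min(n,1+|\log d_i|)\,\mathcal A_i+C\tau_0^{1/2}T.$$

*The constants $c,C>0$ do not depend on $\tau_0$.*

*Proof.* For $\tau\le\tau_0$ put

$$X=\frac{\tau d}{\tau+d}\nabla d,\qquad t_i=\frac\tau{\tau+d_i}.$$

Define $Y_\tau$ by $Y_\tau x_i=X(x_i)$ and $Y_\tau\mu_i=t_i^2\mu_i$. It is a bounded multiple of an admissible field, and $|X|\le\min(d,\tau)$. We have $Y_\tau\log d_i=t_i+O(\tau)$. By Lemma 4,

$$Y_\tau\log\mathcal H_i=-2\nu t_i(1-t_i)+O(\tau),\qquad Y_\tau\log\mathcal A_i\le Ct_i.$$

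Since $t_id_i-t_jd_j=t_it_j(d_i-d_j)$,

$$|X(x_i)-X(x_j)|\le(t_it_j+C\tau)|x_i-x_j|.$$

Thus $s=d_id_j/|x_i-x_j|^2$ satisfies $Y_\tau\log s\ge t_i+t_j-2t_it_j-C\tau\ge-C\tau$. As a function of $s$, $\Theta_0$ satisfies $0\le s\Theta_0'/\Theta_0\le1$. Lemma 4 now gives $Y_\tau\log\Theta(x_i,x_j)\ge-C\tau^{1/2}$. This is trivial if $x_i=x_j$.

If $\mu_i\ge\mu_j$, then $|t_i-t_j|\le|x_i-x_j|/d_i$ gives

$$\nu^{-1}Y_\tau\log\epsilon_{ij}\ge\frac{(t_j^2-t_i^2)(\mu_i^2-\mu_j^2)}{D_{ij}}-C\tau\ge-C(\delta+\tau).$$

Hence $Y_\tau\mathcal E\ge-C(\tau^{1/2}+\delta)\mathcal E$.

Let $Y$ be the sum of the $Y_\tau$ over those $\tau=2^{-j}\tau_0$, $j\ge0$, for which $(\tau/2,\tau]$ contains some $d_i$ at the given point $z$. There are at most $n$ of them. We have

$$\sum_\tau\tau^{1/2}\le C\tau_0^{1/2},\qquad \sum_\tau t_i\le C\min(n,1+|\log d_i|).$$

If $d_i\le\tau_0$, then $\sum_\tau t_i(1-t_i)\ge\frac29$. The remaining $\mathcal H_i$ sum to at most $C_{\tau_0}T^2=o(T)$. Since $k(\mathsf e+\delta T)=o(T)$, the lemma follows from (6). ∎

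## 5. Configurations on curves

For a pair of spaces with an action of the symmetric group $S_k$, let $\mathsf H_*$ denote Borel equivariant homology with coefficients in the sign representation over $\mathbb F$. For a simplicial pair $(P,P')$ with free action outside $P'$, this is the homology of $C_*(P,P')\otimes_{S_k}\mathrm{sgn}$. Let $\Delta$ denote the set of $k$-tuples with two equal entries.

**Lemma 8.** *There is $C_1$ such that, for every power $k$ of $\operatorname{char}\mathbb F$, there is a compact $S_k$-invariant set $Z\subset(\partial\Omega)^k$ with these properties.*

1. *The points of each tuple in $Z$ lie on at most $C_1$ arcs in $\partial\Omega$, of total length at most $C_1$.*
2. *The map $\mathsf H_*(Z,Z\cap\Delta)\to\mathsf H_*(\overline\Omega^k,\Delta)$ is nonzero.*

*Proof.* By the Mayer–Vietoris sequence in $\mathbb R^N$, the map $H_\ell(\partial\Omega;\mathbb F)\to H_\ell(\overline\Omega;\mathbb F)$ is onto. Triangulate $\overline\Omega$ smoothly, and choose an $\ell$-cycle on $\partial\Omega$ that does not bound in $\overline\Omega$. Let $K$ be the barycentric subdivision, regarded as a simplicial set by ordering barycentres by dimension.

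Write the subdivided cycle as $\sum c_a\sigma_a$, with $\sigma_a:\Sigma\to K$ and $\Sigma$ the standard $\ell$-simplex. The $i$-th face of $\sigma_a$ omits its barycentre of dimension $i$. Hence $\sum c_a\partial_i\sigma_a=0$ separately for each $i$. So $s\mapsto\sum c_a\sigma_as$ defines a map of simplicial vector spaces

$$t:\mathbb F[\Sigma]/\mathbb F[\partial\Sigma]\longrightarrow\mathbb F[K].$$

The normalized complex of the source is $\mathbb F$ in degree $\ell$. By the Dold–Kan correspondence [Do], a cocycle taking the value $1$ on our cycle gives a left inverse of $t$. The degreewise exterior power $\Lambda^kt$ therefore has a left inverse too, and is injective on homology.

The target of $\Lambda^kt$ computes $\mathsf H_*(\overline\Omega^k,\Delta)$. Its source computes $\mathsf H_*(\Sigma^k,\Delta')$, where $\Delta'$ consists of the tuples with a repeated entry or an entry in $\partial\Sigma$.

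Let $\pi$ be the simplicial projection of $\Sigma$ onto the $(\ell-1)$-simplex that collapses the last edge. Let $Z_0\subset\Sigma^k$ be the subcomplex of tuples contained in one fibre of $\pi$. Identify the interior of $\Sigma$ with $\mathbb R^{\ell-1}\times\mathbb R$, so that the fibres are vertical lines.

We recall the Fox–Neuwirth decomposition of configuration space by lexicographic order; see [Ka]. Modulo $S_k$ it has exactly one cell of the least dimension $k+\ell-1$, namely $Z_0\setminus\Delta'$. If $\ell=1$ there are no other cells. If $\ell\ge2$, the cells of dimension $k+\ell$ consist of $j$ and $k-j$ points on two vertical lines, with $0<j<k$. The boundary of such a cell has one term for each shuffle, and the orientation sign of the shuffle cancels against $\mathrm{sgn}$. The incidence number is thus $\pm\binom kj$, which is zero in $\mathbb F$.

So $Z_0$ carries a nonzero class of $\mathsf H_{k+\ell-1}(\Sigma^k,\Delta')$. Represent it by a combination of terms $s_1\wedge\dots\wedge s_k$ with $\pi s_1=\dots=\pi s_k$. Its image under $\Lambda^kt$ is nonzero in homology and is carried by the subcomplex

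$$Z=\bigcup_{a_1,\dots,a_k}(\sigma_{a_1}\times\dots\times\sigma_{a_k})(Z_0).$$

Each tuple in $Z$ lies on $\bigcup_a\sigma_a(\pi^{-1}(y))$ for some $y$. This proves property 1. ∎

## 6. Proof of Theorem 2

Let $k$ be a large power of $\operatorname{char}\mathbb F$, and take $n=k$. Put $\mathcal Q=\sum q_id_i\asymp\mathcal A$. Note that $\mathcal Q,\mathcal H,\mathcal E$ do not depend on $\xi$. Define

$$\mathcal K=\{\mathcal H\le\eta L^3,\ \mathcal Q\le\eta L,\ \mathcal E\le\tfrac14\eta L^4\}\subset\mathcal M_k,$$

$$\mathcal X=\{\mathcal Q\ge\eta L\}\cup\{\mathcal E\ge\tfrac14\eta L^4\}.$$

Our deformation will leave $\mathcal K$ only by entering $\mathcal X$.

**Step 1: a linking.** By (B3) there is a compact pair $(P,P')\subset(\{\varphi\le0\},\{\varphi<0\})$, independent of $k$, carrying a nonzero class of $H_*(B,\{\varphi<0\})$.

Let $Z$ be as in Lemma 8 and let $\Lambda$ be a large constant. For $\xi\in P$, $x\in Z$ and $0<t\le t_1$, define $\Gamma(\xi,x,t)\in\mathcal P_k$ as follows. Keep $\xi$, move each point of $x$ along the inner normal to depth $\Lambda/k$, and give every bubble the scale $\mu=t\Lambda/k$. Then $\mathcal Q=\Lambda q$, where $q=\mu^\nu$. Define $t_1$ by $\mathcal Q=\eta L$. In particular $\mu\le1/k$.

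The displaced arcs can be cut into at most $k/2$ pieces of diameter at most $C/k$. So at least $k/2$ pairs of centres are within distance $C/k$. For large $\Lambda$, (2) gives

$$\mathcal E\ge c\,q^2/\eta,\qquad \mathcal H\le C\Lambda^{2-N}q^2/\eta,$$

with $c,C$ independent of $\Lambda$. Fix $\Lambda$ so that $\mathcal E\ge4\mathcal H$. On the image of $\Gamma$ we have $\mathcal H\le C\eta L^2$. Hence every point of this image outside $\mathcal X$ lies in $\mathcal K$, and there (6) gives

$$F\le\varphi+Cq-c\,q^2/\eta\le\varphi+C_0\eta. \tag{12}$$

Let $\Delta_\varepsilon=\{\min_{i\ne j}|x_i-x_j|<\varepsilon\}$. Since $\Delta$ is an equivariant neighbourhood deformation retract, we can fix $\varepsilon>0$ so that $\mathsf H_*(\overline\Omega^k,\Delta)\to\mathsf H_*(\overline\Omega^k,\Delta_\varepsilon)$ is injective. For $0<s<t_1$ put

$$\mathcal L=\{z\in\mathcal P_k:\ \varphi(\xi)\ge0,\ x\notin\Delta_\varepsilon,\ \max_i\mu_i/d_i=s\}.$$

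On $\mathcal L$ we have $\mathcal H\ge cs^{N-2}$, and $\mathcal E\le C\varepsilon^{-N}\mathcal A^2$ by (2). Fix $s$ small, depending on $k$ and $\varepsilon$. Then $\mathcal L\subset\mathcal K\setminus\mathcal X$, and by (6)

$$a:=\inf_{\mathcal L}F>0.$$

Take $t_0<s$ very small, and restrict $\Gamma$ to the product of pairs

$$(P,P')\times(Z,Z\cap\Delta)\times([t_0,t_1],\{t_0,t_1\}).$$

Its relative boundary is mapped into

$$\mathcal X':=\mathcal X\cup\{z\in\mathcal K:F<a\},$$

which is disjoint from $\mathcal L$. Indeed, the image lies in $\mathcal X$ if $x\in\Delta$ or $t=t_1$. If $\xi\in P'$ or $t=t_0$, use (12).

The map $z\mapsto(\xi,x,\max_i\mu_i/d_i)$ sends $(\mathcal P_k,\mathcal P_k\setminus\mathcal L)$ to

$$(B,\{\varphi<0\})\times(\overline\Omega^k,\Delta_\varepsilon)\times(\mathbb R,\mathbb R\setminus\{s\}).$$

Its composition with $\Gamma$ is homotopic to the product of the inclusions. By Lemma 8 and the Künneth formula,

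$$\Gamma\text{ induces a nonzero map into }\mathsf H_*(\mathcal P_k,\mathcal P_k\setminus\mathcal L). \tag{13}$$

**Step 2: a Palais–Smale sequence.** Let $\mathcal W=\{z\in\mathcal K:a/2\le F\le C_0\eta\}$. We claim that $\mathcal W$ contains a sequence along which $|F'|\to0$.

Suppose not. Near each $z\in\mathcal W$ we construct a smooth field $Y$ with $YF\le-c_k<0$ and $|Y\mu_i|\le3k\mu_i$, where $c_k$ is independent of $z$. Throughout a neighbourhood of $z$ it will also satisfy:

- (i) $Y|\xi|\le0$, if $\xi\in\partial B$;
- (ii) $Y\mathcal H\le0$, if $\mathcal H(z)=\eta L^3$;
- (iii) $Y\mathcal Q\ge0$, if $\mathcal Q(z)=\eta L$;
- (iv) $Y$ moves only $\xi$, if $\mathcal E(z)=\frac14\eta L^4$.

On $\mathcal W$ we have $|\varphi|\le C\eta L^4$. Suppose first that $|\nabla\varphi|\ge\eta L^5$. We move only $\xi$, in the unit direction of $-\nabla\varphi$. If $\xi\in\partial B$, we use instead an inward unit direction with $Y\varphi\le-c$, which exists by (B2). Since $YF=Y\varphi+O(T)$, all requirements hold.

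Suppose now that $|\nabla\varphi|<\eta L^5$. By (B1), $\xi\notin\partial B$ and $\varphi=o(\eta)$. Since $F>0$, (6) gives $T\le C\eta L^3$. So (i) and (iv) are vacuous. There are three cases.

*Case $\mathcal H=\eta L^3$.* Use Lemma 7. Treating separately the indices with $d_i<k^{-2N}$, we get $\sum(1+|\log d_i|)\mathcal A_i\le C\eta L^2$. With $\tau_0$ fixed small, both $YF$ and $Y\mathcal H$ are at most $-c\eta L^3$. Also $Y\mathcal Q\ge0$.

*Case $\mathcal H<\eta L^3$ and $\mathcal Q=\eta L$.* Use Lemma 6. Then $Y\mathcal Q>0$, and by (6)

$$YF\le\nu(2F-\mathcal A)+o(\eta)\le-c\eta L.$$

*Case $\mathcal H<\eta L^3$ and $\mathcal Q<\eta L$.* All four conditions are vacuous, and we use the assumed lower bound on $|F'|$.

Shrink each neighbourhood so that it lies in $\mathcal M_k$ and so that every constraint which is strict at $z$ stays strict on it. Patch the fields with a locally finite partition of unity along $\mathcal W$, and average over $S_k$. This gives an equivariant field on $\mathcal P_k$, supported in $\mathcal M_k$, with $YF\le0$ on $\mathcal M_k$ and $YF\le-c_k$ on $\mathcal W$.

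By (i)–(iv), its forward flow keeps $\xi$ in $B$ and preserves both $\{\mathcal H\le\eta L^3\}$ and $\mathcal X$. On $\{\mathcal H\le\eta L^3\}$ it exists for all positive time, because $|Y\log\mu_i|\le3k$ and $d_i\ge c\mu_i$. It preserves $\mathcal X'$ there. By (12), it carries the whole image of $\Gamma$ into $\mathcal X'$ in finite time. This contradicts (13) and proves the claim.

**Step 3: the solution.** By Proposition 5 we obtain a Palais–Smale sequence $u(z_j)+\phi(z_j)$ for $J$, with $z_j\in\mathcal W$, at a level

$$J(u_0)+kc_\infty+a_k,\qquad 0<a_k\le C_0\eta.$$

Pass to a subsequence. Some bubbles have $\mu_i\to0$. The other $n_k$ converge in $\Omega\times(0,\infty)$, since $d_i\ge c\mu_i$. After relabelling, the weak limit is a solution

$$v_k=u_\xi-\sum_{i=1}^{n_k}W_i+\phi_\infty,\qquad\|\phi_\infty\|^2\le Ck^{-N}.$$

Here $|\nabla\varphi(\xi)|\le C\eta L^4$, so $\xi\to0$ as $k\to\infty$.

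The positive parts of the Palais–Smale sequence are at most $C+|\phi(z_j)|$. So the positive part of each profile in Struwe's decomposition is $o(1)$ in $L^{p+1}$. Testing the profile's equation with its positive part and using Sobolev's inequality shows that this part is zero. Every profile is therefore a negative bubble, and

$$J(v_k)-J(u_0)-a_k\in c_\infty\mathbb Z.$$

On the other hand, $J(v_k)=\|v_k\|^2/N=J(u_0)+n_kc_\infty+o(1)$. This gives the energy formula of Theorem 2.

For large $k$ we have $n_k\ge1$. Otherwise $v_k=u_0$, since $u_0$ is isolated, and this contradicts $a_k>0$. The bubble $W_1$ concentrates as $k\to\infty$, so $v_k^-\ne0$. Since $\int u_0^pv_k\to\int u_0^{p+1}$, also $v_k^+\neq0$.

**Step 4: $n_k\to\infty$.** Suppose that $n_k=n$ along a subsequence. The limiting parameters form a point $z\in\mathcal M_n$, and $\phi_\infty\perp\mathcal Z(z)$. By uniqueness $\phi_\infty=\phi(z)$, so $z$ is a critical point of $F$ on $\mathcal M_n$. We show that $\mathcal A_i=o(T)$ for each $i$, passing to further subsequences as needed.

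Suppose first that $d_i\to0$. Let $S$ be the set of $j$ for which $|x_j-x_i|/\min(d_i,d_j)$ stays bounded. For the other $j$ we may assume that this ratio tends to infinity. Dilate the centres and scales of the bubbles in $S$ about the boundary point nearest to $x_i$, and keep the other bubbles fixed. A cutoff at scale $d_i$ shows that this field $Y$ is a bounded multiple of an admissible one.

For $j,l\in S$, the quantity $\epsilon_{jl}$ is invariant, and $Y\log d_j=1+o(1)$. By Lemma 4, $Y\mathcal H_j$ and $Y\mathcal E_{jl}$ are $o(T)$. For $j\in S$ and $l\notin S$, (2) gives

$$\mathcal E_{jl}\le C\sqrt{\mathcal H_j\mathcal H_l}\,\big(d_jd_l/|x_j-x_l|^2\big)^{N/2}=o(T).$$

Hence $0=YF=(\nu+1)\sum_{j\in S}\mathcal A_j+o(T)$.

If instead $x_i$ tends to an interior point, let $S$ be the set of bubbles whose centres tend to that point, and dilate them about it. Now $\mathcal H_j=O(T^2)$ for $j\in S$, and the interactions with the other bubbles are $O(T^2)$. Within $S$ we have $Y\epsilon_{jl}=0$ and $Y\Theta=o(1)$. Hence $0=\nu\sum_{j\in S}\mathcal A_j+o(T)$.

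Thus $\mathcal A=o(T)$. Since $n$ is fixed and $\tau_0$ is arbitrary, Lemma 7 gives $\mathcal H=o(T)$. Lemma 6 then gives $\mathcal E=o(T)$. This contradicts $T=\mathcal A+\mathcal H+\mathcal E>0$. ∎

## 7. Proof of Theorem 3

Suppose that there are finitely many positive solutions, possibly none, and that none is essential. All coefficients are in $\mathbb F$. Choose a simplicial $\ell$-cycle $[V]$ with support $V\subset\Omega$, and a class $\omega\in H^\ell(\overline\Omega)$ with $\omega[V]=1$. Write $SP^k$ for the $k$-th symmetric product.

**Step 1: the test functions of Bahri and Coron.** On $\mathcal S_k=SP^k(V\times[0,R])$ define

$$f_k\big((x_i,t_i)_i\big)=\sum t_iW_{x_i,\mu}.$$

For fixed $k$ and $R$, the following hold as $\mu\to0$.

- (a) $\max J(f_k)\le kc_\infty+o(1)$. Along any sequence with $J(f_k)\to kc_\infty$, we have $t_i\to1$ and $|x_i-x_j|/\mu\to\infty$ for $i\ne j$.
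- (b) There is $k_0$, independent of $R$, such that $\max J(f_{k_0})<k_0c_\infty$ for small $\mu$.

For (a), replace $f_k$ by $v=\sum t_iU_i$ on $\mathbb R^N$, at a cost $o(1)$. Put $h(s)=\frac{s^2}2-\frac{s^{p+1}}{p+1}$. Then

$$J(v)=\sum_i\int\frac{t_iU_i}v\,h\Big(\frac v{U_i}\Big)U_i^{p+1}.$$

Since $h\le1/N$, with equality only at $1$, each term is at most $c_\infty$. Near equality forces $t_iU_i/v\to1$ and $v/U_i\to1$ in measure with respect to $U_i^{p+1}dy$. This proves (a).

For (b), it suffices to consider sequences as in (a). Steps 1–3 of Proposition 5, with $W_0$ omitted and with coefficients $t_i\to1$, give

$$J(f_k)=\sum J(t_iW_i)-\mathcal E+o(\mathcal H+\mathcal E)\le kc_\infty+\big(Ck-ck(k-1)\big)\mu^{N-2}.$$

Here $c,C>0$ depend only on $V$ and $\Omega$, so (b) follows.

Fix $k_0$. Then fix $R$ so large that, for $k\le k_0$ and small $\mu$, $J(f_k)<-c_\infty$ whenever some $t_i=R$.

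**Step 2: separating the levels.** Let $J_+$ be $J$ with $|v|^{p+1}$ replaced by $(v^+)^{p+1}$. Let $\Psi(v)=\sum_u\chi(|v-u|_2^2)$, summed over the positive solutions. Here $\chi$ is a smooth cutoff, chosen so that $\Psi=1$ near each positive solution and $\Psi=0$ near $0$, in $L^2$. Put $I=J_++s\Psi$, with $0<s<1$.

All Palais–Smale sequences and critical points considered below have level at most $(k_0+1)c_\infty$. They eventually lie in a fixed ball, independent of $s$. In that ball $\|J_+'\|$ is bounded below on the support of $\Psi'$, since otherwise a weak limit would be a solution in that support. So for small $s$ the functional $I$ has no new critical points in the ball.

By Struwe's theorem, a Palais–Smale sequence for $I$ then has either weak limit $0$ and level $jc_\infty$, or a positive weak limit $u$ and level $J(u)+s+jc_\infty$. Choose $s$ so that no level of the second kind is a multiple of $c_\infty$. For small $\varepsilon>0$ and $0\le k\le k_0$, the only Palais–Smale level within $2\varepsilon$ of $kc_\infty$ is $kc_\infty$ itself. Put

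$$\mathsf A_k=\{I<kc_\infty+\varepsilon\},\qquad \mathsf B_k=\{I<kc_\infty-\varepsilon\}.$$

**Step 3: $H_*(\mathsf B_k,\mathsf A_{k-1})=0$ for $1\le k\le k_0$.** Fix $\gamma>0$ with $p-3\gamma>1$. Let $I_M$ be obtained from $I$ by replacing the nonlinearity $(t^+)^p$ with

$$g_M(t)=(t^+)^p\big(1+((t/M-1)^+)^2\big)^{-\gamma}.$$

For $t>0$, the ratio $g_M(t)/t^p$ is nonincreasing and $g_M(t)/t^{p-3\gamma}$ is nondecreasing. The growth is subcritical, so $I_M$ is $C^2$ and satisfies the Palais–Smale condition. Also $I_M\downarrow I$ as $M\to\infty$.

We claim that, for large $M$, every critical point of $I_M$ with level in $[(k-1)c_\infty+\varepsilon,\,kc_\infty-\varepsilon]$ is a positive solution of (1). Suppose that $v_j$ are counterexamples, with $M_j\to\infty$. Along a subsequence they converge weakly to a critical point $v$ of $I$. Hence $\Psi'(v_j)=0$ for large $j$. So $v_j>0$ solves $-\Delta v_j=g_{M_j}(v_j)$, and

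$$m_j:=\max v_j=v_j(y_j)>M_j.$$

We use two known facts about positive solutions of $-\Delta v=g(v)$, where $g$ is locally Lipschitz, and $g(t)/t^p$ is positive and nonincreasing for $t>0$.

- Solutions of the Dirichlet problem satisfy $v\le C|v|_1$ in a neighbourhood of $\partial\Omega$. The constant and the neighbourhood depend only on $\Omega$. This is the moving-plane estimate of [DLN].
- If there is a solution on $\mathbb R^N$, it is a multiple of a bubble, and $g(t)/t^p$ is constant on its range [LZ].

By the first fact, $y_j$ stays away from $\partial\Omega$. Put $r_j=(m_j/g_{M_j}(m_j))^{1/2}$. Along a subsequence, $v_j(y_j+r_j\,\cdot)/m_j$ converges locally to an entire solution $U$ with maximum $1$. By the second fact, $m_j/M_j\to1$ and $U$ is a bubble. Thus $g_{M_j}(v_j)=(1+o(1))v_j^p$ uniformly, and $v_j$ is a Palais–Smale sequence for $I$. Its level is not a multiple of $c_\infty$, so $v>0$. By Green's formula, $v_j\ge c>0$ on a closed ball of fixed radius $r_0$ about $y_j$.

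We now apply moving spheres, as in [LZ]. Let $v_j^\lambda$ be the Kelvin transform of $v_j$ in the sphere $|y-y_j|=\lambda$. Outside this sphere it is a subsolution. Fix $\Lambda>0$. For $\lambda\le\Lambda r_j$ and large $j$,

$$v_j^\lambda\le(\lambda/r_0)^{N-2}m_j=O(1/m_j)<v_j\qquad\text{on }|y-y_j|=r_0.$$

The inequality $v_j^\lambda\le v_j$ on $\{\lambda\le|y-y_j|\le r_0\}$ holds for small $\lambda$. By the strong maximum principle and Hopf's lemma it persists up to $\lambda=\Lambda r_j$. Passing to the limit gives

$$\lim_{|y|\to\infty}|y|^{N-2}U(y)\ge\Lambda^{N-2}U(0).$$

This is false for large $\Lambda$, and the claim is proved.

For large $M$, the functionals $I_M$ and $J$ have the same Hessian and the same reduced function $\varphi$ at each positive solution. So they have the same critical groups there, and these vanish. By Morse theory [Ch], the corresponding pair of sublevel sets of $I_M$ has zero homology. These open pairs increase to $(\mathsf B_k,\mathsf A_{k-1})$, which completes Step 3.

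**Step 4: the Bahri–Coron induction.** Let $\partial\mathcal S_k$ be the set where some $t_i\in\{0,R\}$. The $k$-fold product of the chain $[V]\times[0,R]$ does not depend on the order of the factors, because $\ell+1$ is even or $\mathbb F=\mathbb Z/2$. Counting each unordered configuration once, it defines a top-dimensional chain $[\mathcal S_k]$.

The diagonals have codimension $\ell+1\ge2$, so they do not contribute to the boundary. Hence $[\mathcal S_k]$ is a cycle relative to $\partial\mathcal S_k$. The part of its boundary where some $t_i=0$ is, up to sign, the image of $[V]\times[\mathcal S_{k-1}]$.

Represent $\omega$ by a map to a topological abelian group $K(\mathbb F,\ell)$, and sum over the points. This gives classes $\omega_k\in H^\ell(SP^k\overline\Omega)$. The pullback of $\omega_k$ to $\overline\Omega\times SP^{k-1}\overline\Omega$ is $\omega\times1+1\times\omega_{k-1}$. We also write $\omega_k$ for its pullback to $\mathcal S_k$.

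We take $\varepsilon$ small, and then $\mu$ small. Then $I=J$ on the image of $f_k$, and by (a), $f_k$ maps $(\mathcal S_k,\partial\mathcal S_k)$ into $(\mathsf A_k,\mathsf A_{k-1})$. We construct classes

$$\beta_k\in H^{k(\ell+1)}(\mathsf A_k,\mathsf B_k)\quad\text{with}\quad(f_k^*\beta_k)[\mathcal S_k]\ne0,\qquad 0\le k\le k_0. \tag{14}$$

For $k=0$, $\mathcal S_0$ is a point and $f_0=0$. Take for $\beta_0$ the indicator function of the component of $\mathsf A_0$ containing the strict local minimum $0$.

Let $k\ge1$. Regard $SP^k\overline\Omega$ as the set of measures $\sum\delta_{x_i}$, with the dual Lipschitz norm. It is a compact polyhedron, hence a retract of a neighbourhood in the space of measures. Composing the retraction with $v\mapsto(v^+)^{p+1}dy/(Nc_\infty)$ gives a map $\pi:\mathcal V\to SP^k\overline\Omega$ on an open subset $\mathcal V$ of $\mathsf A_k$.

By Step 2, the measures of Palais–Smale sequences at level $kc_\infty$ approach $SP^k\overline\Omega$. Flow for time $\sqrt\varepsilon$ along a negative pseudogradient, truncated to have norm at most $1$. A trajectory from $\mathsf A_k$ that does not reach $\mathsf B_k$ passes through a point where $\|I'\|=o(1)$ as $\varepsilon\to0$. So the flow gives a map

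$$\Phi:(\mathsf A_k,\mathsf B_k)\to(\mathcal V\cup\mathsf B_k,\mathsf B_k).$$

It moves points by at most $\sqrt\varepsilon$, and is homotopic to the identity in $(\mathsf A_k,\mathsf B_k)$.

By Step 3, $H^*(\mathsf A_k,\mathsf B_k)\cong H^*(\mathsf A_k,\mathsf A_{k-1})$. Let $\gamma_k$ be the class corresponding to the coboundary of $\beta_{k-1}$ for the triple $(\mathsf A_k,\mathsf A_{k-1},\mathsf B_{k-1})$. By excision, $\pi^*\omega_k\smile\gamma_k$ is a class on $(\mathcal V\cup\mathsf B_k,\mathsf B_k)$. Define

$$\beta_k=\Phi^*(\pi^*\omega_k\smile\gamma_k).$$

On the open set $\{I\circ f_k>kc_\infty-2\varepsilon\}$, (a) shows that $\pi\Phi f_k$ is defined and uniformly close to the projection onto $SP^k\overline\Omega$. It is therefore homotopic to that projection there. The complement of this set is mapped into $\mathsf B_k$. By excision,

$$f_k^*\beta_k=\omega_k\smile f_k^*\gamma_k.$$

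Points of $\mathcal S_k$ with some $t_i=R$, or with two vanishing $t_i$, are mapped into $\mathsf B_{k-1}$. On the face $V\times\{0\}\times\mathcal S_{k-1}$, the map $f_k$ equals $f_{k-1}$. Therefore

$$
\begin{aligned}
(f_k^*\beta_k)[\mathcal S_k]&=\pm\big((\omega\times1+1\times\omega_{k-1})\smile(1\times f_{k-1}^*\beta_{k-1})\big)\big([V]\times[\mathcal S_{k-1}]\big)\\
&=\pm(f_{k-1}^*\beta_{k-1})[\mathcal S_{k-1}].
\end{aligned}
$$

This proves (14).

By (b), however, $\max I(f_{k_0})<k_0c_\infty$. There is no Palais–Smale level in $[k_0c_\infty-2\varepsilon,k_0c_\infty)$. So the pseudogradient flow deforms $f_{k_0}$ into $\mathsf B_{k_0}$, and $f_{k_0}^*\beta_{k_0}=0$. This contradicts (14). Theorem 3 is proved, and with it Theorem 1. ∎

## References

- [B] A. Bahri, *Critical Points at Infinity in Some Variational Problems*, Pitman Res. Notes Math. 182, 1989.
- [BC] A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, *Comm. Pure Appl. Math.* 41 (1988), 253–294.
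- [BE] G. Bianchi, H. Egnell, A note on the Sobolev inequality, *J. Funct. Anal.* 100 (1991).
- [CF] M. Clapp, J. Faya, Multiple solutions to the Bahri–Coron problem in some domains with nontrivial topology, *Proc. Amer. Math. Soc.* 141 (2013), 4339–4344.
- [Ch] K.-C. Chang, *Infinite Dimensional Morse Theory and Multiple Solution Problems*, Birkhäuser, 1993.
- [CP] M. Clapp, F. Pacella, Multiple solutions to the pure critical exponent problem in domains with a hole of arbitrary size, *Math. Z.* 259 (2008).
- [CW] M. Clapp, T. Weth, Two solutions of the Bahri–Coron problem in punctured domains via the fixed point transfer, *Commun. Contemp. Math.* 10 (2008).
- [DLN] D. G. de Figueiredo, P.-L. Lions, R. D. Nussbaum, A priori estimates and existence of positive solutions of semilinear elliptic equations, *J. Math. Pures Appl.* 61 (1982).
- [DM] S. Deng, M. Musso, High energy sign-changing solutions for Coron's problem, arXiv:1710.01880.
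- [DMPP] M. del Pino, M. Musso, F. Pacard, A. Pistoia, Large energy entire solutions for the Yamabe equation, *J. Differential Equations* 251 (2011).
- [Do] A. Dold, Homology of symmetric products and other functors of complexes, *Ann. of Math.* 68 (1958).
- [GLPY] Y. Guo, B. Li, A. Pistoia, S. Yan, Infinitely many non-radial solutions to a critical equation on annulus, arXiv:1804.01687.
- [GMP] Y. Ge, M. Musso, A. Pistoia, Sign changing tower of bubbles for an elliptic problem at the critical exponent in pierced non-symmetric domains, *Comm. Partial Differential Equations* 35 (2010), 1419–1457.
- [Ka] R. N. Karasev, The genus and the category of configuration spaces, arXiv:0905.0555.
- [KW] J. Kazdan, F. Warner, Remarks on some quasilinear elliptic equations, *Comm. Pure Appl. Math.* 28 (1975).
- [Ło] S. Łojasiewicz, *Ensembles semi-analytiques*, IHÉS, 1965.
- [LZ] Y. Y. Li, L. Zhang, Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations, *J. Anal. Math.* 90 (2003).
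- [St] M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, *Math. Z.* 187 (1984).
- [WY] J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, *J. Funct. Anal.* 258 (2010).
- [Z] Z. Zhao, Green function for Schrödinger operator and conditioned Feynman–Kac gauge, *J. Math. Anal. Appl.* 116 (1986).
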